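# On the stable reduction of étale coverings of $p$-adic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a theorem of Ehrenpreis type for stable reductions. Any two proper curves of genus at least $2$ over $\overline{\mathbb Q}_p$ have finite étale coverings whose stable reductions have isomorphic normalisations, and are glued in the same way at all but an arbitrarily small proportion of their nodes. In particular, any two such curves have étale coverings whose $\ell$-adic cohomology groups are isomorphic as Galois representations, for all $\ell\ne p$.

**Contents**

§0. Introduction/Main Results

§1. Background

§2. Standard coverings of the open disc

§3. Almost standard coverings of $p$-adic curves

§4. Stable reductions of étale coverings of $p$-adic curves

## §0. Introduction/Main Results

Any two compact hyperbolic Riemann surfaces have finite unramified coverings which are arbitrarily close to each other. This is the Ehrenpreis conjecture, proved in [Kahn-Markovic]. Litt suggested looking for a $p$-adic analogue, and asked whether any two proper hyperbolic curves over $\overline{\mathbb F}_p$ have a common finite étale covering (cf. [Heuer], 1.2). We consider the following form of the problem: how nearly can the stable reductions of two $p$-adic curves be made to agree by passing to étale coverings?

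The difficulty lies in the formal fibres. In [Saïdi], coverings of a formal fibre which are unramified along the special fibre are compactified by patching along the boundaries, and the prime-to-$p$ coverings are determined. Coverings which are wildly ramified along the special fibre create new components inside formal fibres. By resolution of nonsingularities ([Tamagawa], [Lepage], [Mochizuki-Tsujimura]), a new component can be placed above any point of any model. In [OpenAI] this is used to construct coverings having a prescribed split sheet. These results control a chosen part of one covering. To compare two unrelated curves one has to account for every component, with its multiplicity.

By a *$p$-adic curve* we mean a proper, smooth, connected curve of genus at least $2$ over $\overline{\mathbb Q}_p$. Write $Y_k$ for the stable reduction of such a curve $Y$, where $k=\overline{\mathbb F}_p$. We prove the following for every prime $p$ (cf. Theorem 4.3).

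**Theorem 1.** *Let $X_1,X_2$ be $p$-adic curves and $\varepsilon>0$. There exist connected finite étale coverings $Y_1\to X_1$ and $Y_2\to X_2$, of the same genus, with the following properties.*

*(i) The curves $Y_{1,k}$ and $Y_{2,k}$ have isomorphic normalisations and the same number $\nu$ of nodes.*

*(ii) The curves $Y_{1,k}$ and $Y_{2,k}$ become isomorphic after deleting at most $\varepsilon\nu$ closed points from each.*

No relation between $X_1$ and $X_2$ is assumed. Since (i) is an exact equality, it solves the cohomological form of the problem (cf. Corollary 4.4).

**Theorem 2.** *Let $Y_1,Y_2$ be as in Theorem 1. They have models over a finite extension $K/\mathbb Q_p$ such that*
$$H^1(Y_1,\mathbb Q_\ell)\simeq H^1(Y_2,\mathbb Q_\ell)$$
*as representations of $\operatorname{Gal}(\overline K/K)$, for every prime $\ell\neq p$. Moreover, the Jacobians of $Y_1$ and $Y_2$ have isomorphic perfectoid universal covers over $\mathbb C_p$.*

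Let $\mathcal C$ be the free abelian group on the isomorphism classes of proper, smooth, connected $k$-curves. Let $c(Y)\in\mathcal C$ be the sum of the classes of the normalised irreducible components of $Y_k$. Among coverings of equal degree, the vectors $c(Y)$ vary in every direction (cf. Corollary 4.5).

**Theorem 3.** *Let $X$ be a $p$-adic curve and $v\in\mathcal C$. There exist connected finite étale coverings $Y,Y'$ of $X$ of the same degree, and an integer $N\ge1$, such that $c(Y)-c(Y')=Nv$.*

We do not prove that $Y_{1,k}$ and $Y_{2,k}$ can be made isomorphic, and we do not settle Litt's question.

The proof has two steps. We first construct a covering of a given curve which, apart from a small exceptional part, consists of pieces whose reductions do not depend on that curve. The components of the exceptional part range over a *finite* set. We then cancel these components exactly, by taking further coverings supported on the standard pieces.

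This plan, an approximate matching followed by an exact correction, is that of [Kahn-Markovic]. The appearance of new components near the zeros of the differential attached to a cyclic $p$-tower is the mechanism of [Lepage] and [Mochizuki-Tsujimura]. We need a count of these components, but not the resolution theorem itself. The quotient by a decomposition group in Lemma 2.3 is a device also used in [OpenAI], §4.

In §1 we recall the facts we need on patching and on tame and cyclic coverings. In §2 we construct the standard pieces. The first step is carried out in §3, and the second in §4.

### Notations

We identify a $p$-adic curve with its Berkovich analytification over $\mathbb C_p$. This does not change the category of finite étale coverings, by GAGA and [Grothendieck], Exposé X, Corollaire 1.8.

From now on a *covering* is finite and étale, and may be disconnected. It is *split* if it is a disjoint union of copies of the base. All radii lie in $|\mathbb C_p^\times|$. We fix a square root of $p$ and put $\rho=|p|^{1/(p-1)}$. The *genus of a point* of type 2 is the genus of its residue curve. Under a finite morphism, the genus of a point is at least that of its image.

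## §1. Background

### 1.1. Wide open curves

We refer to [Bosch-Lütkebohmert] and [Baker-Payne-Rabinoff] for 1.1 and 1.2.

A *wide open* is an analytic curve $W$ obtained from a proper, smooth, connected curve $\overline W$ by removing $s\ge1$ disjoint closed discs. It has $s$ *ends*, each represented by an open annulus. Conversely, one obtains a compactification $\overline W$ by patching a disc to each of these annuli. The analytic formal fibres of a smooth curve are wide opens (cf. [Saïdi], Remark 3.1). So is a connected covering of a wide open which is a union of annuli above each end.

Put
$$g(W)=g(\overline W),\qquad \kappa(W)=2g(W)-2+s.$$
We use the same notation, with $s=0$, for proper curves. We call $W$ *hyperbolic* if $\kappa(W)>0$. In this case let $W_k$ be the stable marked reduction of $\overline W$, marked at one point in each removed disc.

The marked curve $W_k$ depends only on $W$. Its components correspond to the points of type 2 of $W$ having no neighbourhood which is an open annulus. These include all points of positive genus. Write $c(W)\in\mathcal C$ for the sum of the normalised components of $W_k$. We extend $c$ and $\kappa$ additively to disjoint unions.

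A normalised component of genus $\gamma$ with $b$ special points (marked points and branches of nodes) contributes $2\gamma-2+b$ to $\kappa(W)$. By stability,
$$2\gamma-2+b\ \ge\ \max(1,\gamma,b/3).\tag{1}$$

### 1.2. Patching

Let $Y$ be a proper curve or a wide open. A *decomposition* of $Y$ is a finite open cover by wide opens $W_i$, called *pieces*, whose overlaps are pairwise disjoint open annuli. Each of these annuli represents an end of each of the two pieces containing it. Then $\kappa(Y)=\sum\kappa(W_i)$.

If all pieces are hyperbolic, $Y_k$ is obtained from the $W_{i,k}$ by identifying the two marked points belonging to each annulus. In particular,
$$c(Y)=\sum_i c(W_i).\tag{2}$$

Coverings of the pieces, together with arbitrary isomorphisms between their restrictions to the annuli, patch to a covering of $Y$.

### 1.3. Tame coverings

A Galois covering of degree prime to $p$ of an open disc is split. Such a covering of an open annulus is a disjoint union of Kummer coverings $t\mapsto t^e$. For each $e$ prime to $p$, the Kummer covering of degree $e$ is unique up to isomorphism ([Berkovich], 6.3).

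Let $W$ be a wide open and $\ell\ne p$ a prime. Let $H_\ell(W)\subset H^1(W,\mathbb F_\ell)$ be the group of classes which split near every end. By the above, $H_\ell(W)=H^1(\overline W,\mathbb F_\ell)$, so this group has dimension $2g(W)$. If $W'\to W$ is a Galois covering of wide opens whose group $\Gamma$ is a $p$-group, then
$$H_\ell(W)=H_\ell(W')^\Gamma.\tag{3}$$
Indeed, the analogous equality holds for $H^1$, and a covering of $p$-power degree of an annulus kills no non-zero $\mathbb F_\ell$-class.

We also use the tame Belyi theorem.

**Theorem 1.3.1** ([Saïdi1], Théorème 5.6, for $p>2$; [Sugiyama-Yasuda] for $p=2$). *Every proper, smooth, connected $k$-curve $C$ admits a finite, tamely ramified morphism to $\mathbb P^1_k$ which is étale outside $\{0,1,\infty\}$.*

Such a morphism lifts to a morphism $\beta:P\to\mathbb P^1_{\mathbb C_p}$ which is étale outside $\{0,1,\infty\}$, where $P$ has good reduction $C$ ([Grothendieck], Exposé XIII, §2). Above the residue discs of $0,1,\infty$ it is a disjoint union of maps $t\mapsto t^e$ with $p\nmid e$. It is split above every other residue disc. We call $\beta$ a *tame Belyi map*.

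### 1.4. Cyclic $p$-towers

Let $X$ be a $p$-adic curve and $\iota:X\to J$ an Abel–Jacobi embedding. For $\chi\in\operatorname{Hom}(T_pJ,\mathbb Z_p(1))$, push out the torsor $[p^n]:J\to J$ along $\chi\bmod p^n$, and pull it back to $X$. This gives a tower of $\mu_{p^n}$-torsors $X_{\chi,n}\to X$. They are connected if $\chi$ is surjective.

**Lemma 1.4.1.** *There is a $\mathbb Z_p$-linear map $\chi\mapsto\omega_\chi\in H^0(X_{\mathbb C_p},\Omega^1)$, whose image spans the target over $\mathbb C_p$, with the following property. Each $b\in X(\mathbb C_p)$ has a neighbourhood carrying a unit $u$ such that $u(b)=1$, $du/u=\omega_\chi$, and $X_{\chi,n}$ is given there by $y^{p^n}=u$ for all $n$.*

*Proof.* Choose a finite extension of $\mathbb Q_p$ over which $J$ has semi-abelian reduction. The formal group $\widehat J$ of the Néron model is $p$-divisible, and $T_p\widehat J$ is a direct summand of $T_pJ$. By Cartier duality, the restriction of $\chi$ to $T_p\widehat J$ is induced by a homomorphism $u_\chi:\widehat J\to\widehat{\mathbb G}_m$ over $\mathcal O_{\mathbb C_p}$.

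By [Tate], §4, Proposition 11, no non-zero tangent vector of $\widehat J$ is killed by all these homomorphisms. So the invariant differentials $du_\chi/u_\chi$ span $H^0(J_{\mathbb C_p},\Omega^1)$. Let $\omega_\chi$ be the corresponding differential on $X$.

On the generic fibre of $\widehat J$, which is an open subgroup of $J$, the pushed-out torsor is $y^{p^n}=u_\chi$. Its isomorphism class on $J$ is invariant under translation. So we may take $u=u_\chi(\iota(\cdot)-\iota(b))$. ∎

A $\mathbb Z_p$-submodule which spans a $\mathbb C_p$-vector space is Zariski dense in it. The canonical system has no base points, so Bertini's theorem gives a surjective $\chi$ for which $\omega_\chi$ has only simple zeros. We may also require that $\omega_\chi$ does not vanish at a given point.

## §2. Standard coverings of the open disc

The objects in this section depend only on $p$. For $n\ge0$ put
$$\Delta=\{|x|^2<\rho\},\qquad D_n=\{|y-1|<\rho^{1/p^n}\},$$
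$$G_n=\{(x,y):x\in\Delta,\ y^{p^n}=\exp(x^2)\}.$$
The disc $D_n$ is the inverse image of $D_0$ under $y\mapsto y^{p^n}$. Hence the $\mu_{p^n}$-torsor $G_n\to\Delta$ can also be written as
$$G_n=\{(x,y):y\in D_n,\ x^2=p^n\log y\}.\tag{4}$$

**Lemma 2.1.** *The curve $G_n$ is a wide open with one end.*

*Proof.* By (4), $G_n$ is a ramified double cover of a disc, so it is connected. It is a component of the inverse image of $\Delta$ in $y^{p^{n+1}}=\exp(px^2)$, which is a covering of the closed disc $|x|^2\le\rho$. So it is a formal fibre, and hence a wide open.

Suppose $G_n$ were disconnected above an annulus representing the end of $\Delta$. Then $n\geq1$, and $G_1$ would be split above this annulus. Patching $G_1$ with a split covering would give a connected étale covering of $\mathbb P^1$ of degree $p$, which is impossible. ∎

**Proposition 2.2.** *There is a constant $\kappa_0$ such that $\kappa(G_n)\ge p^n-\kappa_0$ for all $n$.*

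*Proof.* Put $(h,q)=((p-1)/2,\,p)$ if $p$ is odd, and $(h,q)=(1,4)$ if $p=2$. In both cases $h/q=(p-1)/(2p)$. We first find a closed disc in $\{|y-1|<1\}$ with stabiliser $\mu_q$ in $\mu_{p^\infty}$, such that the curve $s^2=\log y$ has a point $\xi$ of genus $h$ above the boundary point of this disc.

Suppose $p$ is odd. Put $y=1+\pi t$, where $\pi^{p-1}=-p$ and $|t|\le1$. Then $\pi^{-1}\log y$ reduces to $t-t^p$, which gives a point of genus $(p-1)/2$. The disc has radius $\rho$, so its stabiliser is $\mu_p$.

Suppose $p=2$, and let $i^2=-1$. Choose $y_0$ with $|y_0-1|<1$ and $\log y_0=1/(2i)$. Put $y=y_0(1+t)$ and $Q=1+it+\frac{1-i}{2}t^2$. Then
$$2i\log y=Q^2+\Big(\frac{2i}3-1-i\Big)t^3+2i\sum_{l\ge5}\frac{(-1)^{l-1}}{l}\,t^l .$$
Substitute $t=(1+i)\tau$ with $|\tau|\le1$. Then $Q$ reduces to $1$. In $2i\log y-Q^2$, the coefficient of $\tau^3$ has valuation $2$. For $l\ge5$ the coefficient of $\tau^l$ has valuation $1+l/2-v_2(l)$, which equals $2$ for $l=8$ and is larger otherwise. The substitution $(1+i)s=Q+2z$ therefore gives the reduction
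$$z^2+z=\alpha\tau^3+\alpha'\tau^8,\qquad\alpha\ne0,$$
which has genus $1$. The disc has radius $|2|^{1/2}$, so its stabiliser is $\mu_4$.

Now choose $n_0\ge2$ such that $D_{n_0}$ contains this disc. For $l\ge n_0$, its translates under $\mu_{p^l}$ give $p^l/q$ points of genus $h$ on $G_l$. At these points $|x|^2=|p|^l\,|\log y(\xi)|$, which is non-zero.

For $n\ge l$ the covering $G_n\to G_l$ preserves $x$. So the points of $G_n$ lying above those just found are distinct for distinct $l$, and each has genus at least $h$. Hence
$$g(G_n)\ge\frac{p-1}{2p}\sum_{l=n_0}^np^l=\frac{p^n-p^{n_0-1}}2.$$
The assertion follows, since $\kappa(G_n)=2g(G_n)-1$. ∎

The next covering will join sheets of type $G_m$ to a split sheet.

**Lemma 2.3.** *There exist integers $m,r\ge1$, an annulus $A=\Delta\setminus\Delta^-$ with $\Delta^-$ a closed disc centred at $0$, and a covering $L\to\Delta$, with the following properties. The curves $G_m$ and $L$ are wide opens of positive genus, $G_m|_A$ is an annulus, and*
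$$L|_A\simeq A\sqcup(G_m|_A)^{\sqcup r}$$
*as coverings of $A$.*

*Proof.* By Proposition 2.2 we can choose $m$ with $g(G_m)>g(G_{m-1})$ and $g(G_m)\ge2$. Put $\Gamma=\mu_{p^m}$ and fix a prime $\ell\ne p$. Let $H$ be the $\Gamma$-stable complement of the $\mu_p$-invariants in $H_\ell(G_m)$. By (3), $H\neq0$. Let $E$ be the dual of $H$. Every non-trivial subgroup of $\Gamma$ contains $\mu_p$, so $\Gamma$ acts freely on both $H\setminus\{0\}$ and $E\setminus\{0\}$.

The classes in $H$ define a connected Galois covering $G'\to G_m$ with group $E$. It is Galois over $\Delta$, with group an extension of $\Gamma$ by $E$. Choose $A$ so thin that $G_m|_A$ is an annulus above which $G'$ splits. The stabiliser of a component of $G'|_A$ maps isomorphically onto $\Gamma$. We identify it with $\Gamma$ and put $L=G'/\Gamma$.

The covering $L|_A$ corresponds to the $\Gamma$-set $(E\rtimes\Gamma)/\Gamma=E$. This consists of one fixed point and $r=(|E|-1)/p^m$ free orbits, which gives the stated isomorphism.

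Finally, let $\ell'\ne p,\ell$ be a prime. The covering $G'\to G_m$ extends to an étale covering of compactifications. So each non-trivial character of $E$ occurs in $H_{\ell'}(G')\otimes\overline{\mathbb F}_{\ell'}$ with multiplicity $2g(G_m)-2>0$. The group $\Gamma$ permutes these eigenspaces freely, and hence has a non-zero invariant vector. By (3), $g(L)>0$. ∎

We fix $m,r,A,L$ for the rest of the paper. The end of $L$ represented by the copy of $A$ is its *distinguished end*.

**Lemma 2.4.** *For each $e\geq1$ prime to $p$ there is a connected covering $L_e\to L$ of degree $e^3$ with the following property. Above the distinguished annulus it is a union of $e^2$ Kummer coverings of degree $e$, and above the other $r$ annuli of $L|_A$ it is split.*

*Proof.* Form $\overline L$ by patching discs along these annuli, and let $z$ be the centre of the disc at the distinguished end. The group $\pi_1(\overline L\setminus\{z\})$ is free on generators $a_i,b_i$ for $1\le i\le g(L)$, and inertia at $z$ is generated by $\prod[a_i,b_i]$.

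Send $a_1,b_1$ to the standard generators of the Heisenberg group over $\mathbb Z/e\mathbb Z$, and send the other generators to $1$. The image has order $e^3$, and the image of inertia has order $e$. Restrict the resulting covering to $L$ and apply 1.3. ∎

## §3. Almost standard coverings of $p$-adic curves

Let $X$ be a $p$-adic curve of genus $g$. Let $\chi$ be surjective and such that $\omega_\chi$ has simple zeros, and let $\Sigma\subset X(\mathbb C_p)$ be a finite set containing these zeros. For $b\in\Sigma$, let $u$ be as in Lemma 1.4.1. For every sufficiently large integer $a\geq1$ we obtain pairwise disjoint open discs $\Delta_{b,a}$ as follows.

* If $\omega_\chi(b)=0$, there is a local coordinate $x$ at $b$ with $u=\exp(x^2)$. Put $\Delta_{b,a}=\{|x|^2<|p|^a\rho\}$, and identify it with $\Delta$ by means of $x/p^{a/2}$. For $n\ge a$, its inverse image in $X_{\chi,n}$ consists of $p^a$ copies of $G_{n-a}$.
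* If $\omega_\chi(b)\ne0$, there is a local coordinate $x$ at $b$ with $u=\exp(x)$. Put $\Delta_{b,a}=\{|x|<|p|^a\rho\}$. For $n\geq a$, its inverse image consists of $p^a$ copies of $D_{n-a}$. In each copy, the fibre above $b$ is $\mu_{p^{n-a}}$. In particular $X_{\chi,n}$ splits above $\Delta_{b,n}$.

Fix $a$. Remove from each $\Delta_{b,a}$ a concentric closed disc, and let $O_{\chi,n}\subset X_{\chi,n}$ be the inverse image of what remains of $X$. We take the closed discs so large, depending on $n$, that $O_{\chi,n}$ meets each copy of $G_{n-a}$ or $D_{n-a}$ in an annulus.

Each of these copies has one end, so $O_{\chi,n}$ is connected. It is a hyperbolic wide open, and together with these copies it forms a decomposition of $X_{\chi,n}$. Its marked reduction does not change if the closed discs are enlarged.

**Proposition 3.1.** *As $n$ varies, $\kappa(O_{\chi,n})$ is bounded and $c(O_{\chi,n})$ takes only finitely many values.*

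*Proof.* We have $\kappa(X_{\chi,n})=(2g-2)p^n$, and $\omega_\chi$ has $2g-2$ zeros. By additivity and Proposition 2.2,
$$\kappa(O_{\chi,n})\le(2g-2)p^n-(2g-2)p^a(p^{n-a}-\kappa_0)+p^a|\Sigma|.$$
The right-hand side does not depend on $n$. By (1), the number of components of the reduction of $O_{\chi,n}$ is bounded, and so is the sum of their genera.

The components of positive genus correspond to the points of positive genus of $X_{\chi,n}$ lying above $X\setminus\bigcup_b\Delta_{b,a}$. The sum of their genera is non-decreasing in $n$, hence eventually constant. From then on, $X_{\chi,n+1}\to X_{\chi,n}$ induces a bijection on these points which preserves the genus. The induced maps of residue curves have degree dividing $p$.

A map of degree $p$ between curves of the same positive genus is either purely inseparable or an étale isogeny of curves of genus one. In the second case the dual isogeny is purely inseparable. So in all cases the two curves are Frobenius twists of each other. A curve over $\overline{\mathbb F}_p$ has only finitely many Frobenius twists, and the assertion follows. ∎

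**Construction 3.2.** Choose $\chi$ as above, and a zero $b$ of $\omega_\chi$. Choose a second surjective character $\chi'$ such that $\omega_{\chi'}$ has simple zeros and $\omega_{\chi'}(b)\ne0$. For $\chi$, let $\Sigma$ be the set of zeros of $\omega_\chi$. For $\chi'$, let it be the set of zeros of $\omega_{\chi'}$ together with $b$. We write $\Delta'_{b,a}$ for the discs at $b$ attached to $\chi'$.

Fix an integer $a$ which is large enough for both characters. Let $n\ge a+m+3$, and let $j\ge n$ be so large that $\Delta_{b,j}\subset\Delta'_{b,n}$. Put
$$U=X_{\chi,j+m},\qquad V=X_{\chi',n}.$$
Identify $\Delta_{b,j}$ with $\Delta$. Above this disc, $U$ consists of $p^j$ copies of $G_m$, and $V$ consists of $p^n$ split sheets. Consider the following two coverings:

* above $X\setminus\Delta^-$, the restriction of $r$ copies of $U$ and $p^{j-n}$ copies of $V$;
* above $\Delta$, the union of $p^j$ copies of $L$.

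By Lemma 2.3, each of them restricts on $A$ to $rp^j$ copies of $G_m|_A$ and $p^j$ split sheets. Patch them so that every copy of $L$ is joined to each of the $r$ copies of $U$. This gives a covering
$$Z\to X\quad\text{of degree }p^j(1+rp^m).$$
The curves $U$ and $V$ remain connected above $X\setminus\Delta^-$, because $G_m$ and $\Delta$ have one end. Hence $Z$ is connected.

Above $\Delta'_{b,n-2}$, each copy of $V$ contains $p^{n-2}$ copies of $D_2$. In forming $Z$ we have removed from such a copy $p^2$ closed discs, centred at the points of $\mu_{p^2}$. At each of them we have attached a copy of $L$ by its distinguished end. We call the resulting wide open a *block*. The curve $Z$ contains $p^{j-2}$ disjoint blocks.

**Proposition 3.3.** *The curve $Z$ has a decomposition into hyperbolic pieces of the following two kinds.*

*(i) The exceptional pieces: $r$ copies of $O_{\chi,j+m}$ and $p^{j-n}$ copies of $O_{\chi',n}$.*

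*(ii) The standard pieces, which include the $p^{j-2}$ blocks.*

*The patching can be chosen so that the marked reductions of the standard pieces, and the identifications between their marked points, depend only on $(g,a,n,j)$. In particular,*
$$c(Z)=c_0+r\,c(O_{\chi,j+m})+p^{j-n}c(O_{\chi',n}),\tag{5}$$
*where $c_0\in\mathcal C$ depends only on $(g,a,n,j)$.*

*Proof.* Start from the decompositions of $U$ and $V$ described before Proposition 3.1. The standard pieces are the following.

1. The copies of $G_{j+m-a}$ above the zeros of $\omega_\chi$ other than $b$, and the copies of $G_{n-a}$ above the zeros of $\omega_{\chi'}$.
2. The copies of $G_{j+m-a}$ above $b$, with the inverse image of $\Delta^-\subset\Delta_{b,j}$ removed.
3. The copies of $D_{n-a}$ above $b$, with the closed discs $|y-\zeta|\le\rho^{1/p}$, $\zeta\in\mu_{p^{n-a}}$, removed. There is one such disc in each translate of $D_2$.
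4. The blocks.

Those of type 1 have positive genus, and the others have at least three ends. The pieces of types 1, 2 and 3 do not depend on $X$. The marked reduction of a block is obtained from that of $(\mathbb P^1;\mu_{p^2}\cup\{\infty\})$ by attaching $L_k$ at each point of $\mu_{p^2}$. So it does not depend on $X$ either.

The numbers of pieces and of their ends depend only on $(g,a,n,j)$. We may therefore match the ends in the same way for every $X$. Formula (5) follows from (2). ∎

For large $n$, there are many more blocks than exceptional pieces. This is what makes the correction in the next section possible.

## §4. Stable reductions of étale coverings of $p$-adic curves

Put $S=\mu_{p^2}\cup\{\infty\}\subset\mathbb P^1$. Let $\beta:P\to\mathbb P^1$ be a tame Belyi map followed by a Möbius transformation which sends $0,1,\infty$ to three points of $\mu_{p^2}$. We call such a map *adapted*. Write $d$ for its degree and $e_z$ for its ramification index at $z\in P$.

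For a marked curve we again write $c$ for the sum of the normalised components of its stable marked reduction. Define elements of $\mathcal C\otimes\mathbb Q$ by
$$\lambda_e=e^{-2}c(L_e)-e\,c(L),$$
$$\delta(\beta)=\frac1d\Big(c(P,\beta^{-1}S)-d\,c(\mathbb P^1,S)+\sum_{z\in\beta^{-1}(\mu_{p^2})}\lambda_{e_z}\Big).$$
They do not depend on any choice made in §3. Note that $\lambda_1=0$.

**Lemma 4.1.** *Let $\beta$ be adapted, and let $N$ be a positive integer divisible by all the $de_z^2$. Every block $B$ has a covering $B'\to B$ of degree $N$, split above the annuli joining $B$ to the other pieces, such that*
$$c(B')=N\big(c(B)+\delta(\beta)\big).$$

*Proof.* Let $B^\circ$ be the copy of $D_2$ in $B$ with its $p^2$ closed discs removed. View it inside $\mathbb P^1$. Filling in its end annuli gives pairwise disjoint open discs $Q_\zeta\ni\zeta$, for $\zeta\in S$.

Each $Q_\zeta$ contains at most one of the three chosen points. In the coordinate in which these points are $0,1,\infty$, an open disc containing the Gauss point contains at least two of them. So in this coordinate each $Q_\zeta$ lies in a residue disc. By 1.3, $\beta^{-1}(Q_\zeta)$ is a disjoint union of discs, one for each $z$ above $\zeta$, and $\beta$ is a Kummer map of degree $e_z$ on the disc containing $z$. In particular $\beta$ splits above $Q_\infty$, and $\beta^{-1}(B^\circ)$ is a wide open with
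$$c(\beta^{-1}(B^\circ))=c(P,\beta^{-1}S).$$

Take $N/d$ copies of $\beta^{-1}(B^\circ)$. Above the copy of $L$ attached at $\zeta$, take $N/(de_z^2)$ copies of $L_{e_z}$ for each $z\in\beta^{-1}(\zeta)$. By Lemma 2.4, these coverings are isomorphic above the common annuli, so they patch to a covering $B'\to B$. It splits above the ends of $B$. The formula for $c(B')$ follows from (2) and the equality $\sum_{z\mapsto\zeta}e_z=d$. ∎

**Proposition 4.2.** *The elements $\delta(\beta)$, with $\beta$ adapted, span $\mathcal C\otimes\mathbb Q$.*

*Proof.* Let $\mathcal V$ be their span. The stable marked reduction of $(\mathbb P^1,S)$ has $p+1$ components. A central one carries $\infty$, and meets one further component for each coset of $\mu_p$ in $\mu_{p^2}$.

Let $e>1$ be prime to $p$, and let $\beta$ be the cyclic map of degree $e$ branched at two points $\zeta,\zeta'\in\mu_{p^2}$. It is adapted. The stable marked reduction of $(P,\beta^{-1}S)$ has one component above each component on the path from $\zeta$ to $\zeta'$, and $e$ components above each of the others. All of them are rational. Their number is
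$$1+ep\quad\text{if }\zeta'/\zeta\in\mu_p,\qquad\qquad 3+e(p-2)\quad\text{otherwise}.$$
In both cases $\sum_z\lambda_{e_z}=2\lambda_e$. Subtracting the two values of $e\,\delta(\beta)$ gives $2(e-1)[\mathbb P^1_k]\in\mathcal V$. Hence $[\mathbb P^1_k]\in\mathcal V$. Either of the two values now shows that $\lambda_e\in\mathcal V$.

Let $C$ be a proper, smooth, connected $k$-curve of positive genus. By Theorem 1.3.1 there is an adapted $\beta$ such that $P$ has good reduction $C$. Then $c(P,\beta^{-1}S)$ is the sum of $[C]$ and a multiple of $[\mathbb P^1_k]$. All terms of $d\,\delta(\beta)$ other than $[C]$ lie in $\mathcal V$. Hence $[C]\in\mathcal V$. ∎

The following statement contains Theorem 1.

**Theorem 4.3.** *Let $(X_i)_{i\in I}$ be a finite family of $p$-adic curves, let $v_i\in\mathcal C$, and let $\varepsilon>0$. There exist connected coverings $Y_i\to X_i$, all of the same genus, and an integer $N\ge1$, such that*
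$$c(Y_i)+Nv_i\quad\text{is independent of }i.$$
*If all the $v_i$ are zero, then the $Y_{i,k}$ have the same number $\nu$ of nodes, and the coverings can be chosen so that any two of the $Y_{i,k}$ become isomorphic after deleting at most $\varepsilon\nu$ closed points from each.*

*Proof.* Replace $X_i$ by a connected covering of degree $\prod_{i'\ne i}(g(X_{i'})-1)$. Then all the $X_i$ have the same genus $g$. Choose characters $\chi_i,\chi_i'$ as in Construction 3.2, and one integer $a$ which works for all of them.

*Step 1: choice of the constants.* By Proposition 3.1, there is a finite set $F\subset\mathcal C$ containing the $v_i$ and the elements $c(O_{\chi_i,n})$, $c(O_{\chi_i',n})$, for all $i$ and all $n\geq a$. By Proposition 4.2, there are adapted maps $\beta_1,\dots,\beta_s$ and positive integers $N_0,M$ such that each $f\in F$ can be written as
$$f=\frac1{N_0}\sum_{t=1}^sf_t\,\delta(\beta_t),\qquad f_t\in\mathbb Z,\quad|f_t|\le M.$$

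Choose a multiple $N$ of $N_0$ such that Lemma 4.1 applies to every $\beta_t$ in degree $N/N_0$. Add split sheets to the coverings it provides. For every block $B$ and every $t$, we obtain a covering $B_t\to B$ of degree $N$, split above the ends of $B$, with
$$c(B_t)=N\,c(B)+\frac N{N_0}\,\delta(\beta_t).\tag{6}$$

None of these choices depends on $n$ or $j$. Now take $n\geq a+m+3$ so large that $p^{n-2}>2sM(r+2)$. Then take $j$ large enough for all $i$. Let $Z_i\to X_i$ be the coverings of Proposition 3.3. They have the same genus.

Put $T=M(r+2)p^{j-n}$. By (5),
$$c(Z_i)+v_i=c_0+\frac1{N_0}\sum_ta_{it}\,\delta(\beta_t),\qquad a_{it}\in\mathbb Z,\quad|a_{it}|\le T.\tag{7}$$
Our choice of $n$ gives $2sT+1\le p^{j-2}$. So we can reserve $2sT+1$ blocks, in the same positions for all $i$.

*Step 2: the correction.* For each $t$, choose $T-a_{it}$ reserved blocks of $Z_i$, using different blocks for different $t$. Put the covering $B_t$ above each of them. Above the union of all the other pieces, put the split covering of degree $N$. These patch to a covering $Y_i'\to Z_i$ of degree $N$. By (2), (6) and (7),
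$$c(Y_i')+Nv_i=N\Big(c_0+\frac T{N_0}\sum_t\delta(\beta_t)\Big),$$
which is independent of $i$.

*Step 3: connectedness.* At least one reserved block has not been used. Let $A_0$ be the distinguished annulus of a copy of $L$ in this block. Undo the patching of $Z_i$ along $A_0$. The resulting curve is still connected: every copy of $L$ is joined to every copy of $U$, and every copy of $V$ is joined to $p^n>1$ copies of $L$. It has two ends, both represented by $A_0$.

Let $R_1,\dots,R_h$ be the connected components of the pull-back of $Y_i'$ to this curve. Each of them is split above both ends, and has at least one sheet above each. Match the $N$ sheets above the first end with the $N$ sheets above the second, in such a way that $R_l$ is joined to $R_{l+1}$ for every $l<h$.

This gives a connected covering $Y_i\to Z_i$ of degree $N$. It has a decomposition into the same hyperbolic pieces as $Y_i'$, so $c(Y_i)=c(Y_i')$. The $Y_i$ have the same genus because the $Z_i$ do. This proves the first assertion.

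*Step 4: comparison of the nodes.* Suppose all the $v_i$ are zero. The number of nodes of a stable curve is determined by its arithmetic genus and its normalisation. So this number $\nu$ is independent of $i$. The covering $Y_i\to Z_i$ splits above the $rp^j$ non-distinguished end annuli of the copies of $L$. Hence $\nu\ge Np^j$.

Call a component of $Y_{i,k}$ *good* if it comes from a piece lying above a standard piece of $Z_i$ other than a reserved block. Call it *bad* otherwise. The covering $Y_i\to Z_i$ is split above the union of these standard pieces. By Proposition 3.3, the union of the good components, marked at the points where it meets the bad ones, is therefore independent of $i$.

Since $c(Y_i)$ is independent of $i$ as well, so is the normalisation of the union of the bad components. Thus, for $i,i'\in I$, the identification of the good parts extends to an isomorphism between the normalisations of $Y_{i,k}$ and $Y_{i',k}$.

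The bad components contribute
$$N\Big(r\,\kappa(O_{\chi_i,j+m})+p^{j-n}\kappa(O_{\chi_i',n})+(2sT+1)\,\kappa(B)\Big)$$
to $\kappa(Y_i)$, where $\kappa(B)=p^2\kappa(L)+p^2-1$. By Proposition 3.1, this is at most $M'Np^{j-n}$, with $M'$ independent of $i$, $n$ and $j$. By (1), the bad components of each curve carry at most $3M'Np^{j-n}$ branches of nodes.

On the common normalisation of the bad components, take all points which are branches of nodes of $Y_{i,k}$ or of $Y_{i',k}$. Delete their images from both curves. The remaining open curves are isomorphic. The number of points deleted from each is at most
$$6M'Np^{j-n}\le6M'p^{-n}\nu.$$
It suffices to have chosen $n$ with $6M'p^{-n}\le\varepsilon$. ∎

**Corollary 4.4.** *Theorem 2 holds.*

*Proof.* The abelian part of the semi-abelian reduction of $\operatorname{Jac}(Y_i)$ is the product of the Jacobians of the normalised components of $Y_{i,k}$. So these abelian parts are isomorphic. Since $g(Y_1)=g(Y_2)$, the toric parts have the same rank $t$.

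Choose $K$ so that both curves have stable reduction over $K$. Enlarge it so that all components, all branches of nodes, and an isomorphism between the normalisations are defined over its residue field. By [Grothendieck1], Exposé IX, inertia acts unipotently on $H^1(Y_i,\mathbb Q_\ell)$, and the weight filtration has graded pieces
$$\mathbb Q_\ell^{\,t},\qquad H^1(Y_{i,k}^{\mathrm{nor}},\mathbb Q_\ell),\qquad\mathbb Q_\ell(-1)^t,$$
of weights $0,1,2$. A lift of Frobenius splits this filtration, since the weights are distinct. The monodromy operator maps the third summand isomorphically onto the first and kills the other two. Hence the two Weil–Deligne representations are isomorphic, and so are the Galois representations.

Finally, let $J_1,J_2$ be abelian varieties over $\mathbb C_p$. By [Heuer], Theorem 1.1, their universal covers $\varprojlim_{[N]}J_i$ are isomorphic as perfectoid groups if and only if their reductions have equal toric ranks and isogenous abelian parts. This gives the last assertion. ∎

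**Corollary 4.5.** *Theorem 3 holds.*

*Proof.* Apply Theorem 4.3 with $X_1=X_2=X$, $v_1=0$ and $v_2=v$. The two coverings have the same genus, and hence the same degree. ∎

**Examples 4.6.** Let $X_1$ have good reduction and let $X_2$ be a Mumford curve. The Jacobian of every covering of $X_2$ has positive toric rank. So one cannot require the curves $Y_i$ in Theorem 1 to have good reduction.

The same pair shows that Theorems 1 and 2 have no analogue in residue characteristic zero. There, every étale covering of $X_1$ has potentially good reduction, while no étale covering of $X_2$ does.
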